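\documentclass[12pt]{amsart}
\usepackage[textwidth=400pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\Z{\mathbb Z}
\newcommand\s{\mathfrak s}
\newcommand\tf{\mathfrak t}
\newcommand\HMh{\widehat{HM}}
\newcommand\HMb{\overline{HM}}
\newcommand\vol{\operatorname{vol}}
\newcommand\hol{\operatorname{hol}}
\newcommand\ch{\operatorname{ch}}
\newcommand\ind{\operatorname{ind}}
\newcommand\To{\longrightarrow}

\begin{document}

\title[Liouville domains with $b^+=0$]{Holomorphic curves and capacities of Liouville domains with $b^+=0$}
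\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every four-dimensional Liouville domain with $b^+=0$ has finite Hofer--Zehnder capacity.

This follows from an existence theorem for holomorphic curves through prescribed points: Hutchings' elementary capacities of such a domain are all finite, and their asymptotics recover its volume.

The theorem covers contractible Stein domains and the Liouville domains attached to Anosov flows. The latter have disconnected boundary, and give a negative answer to a question of Beiner.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Motivation}
Let $(W,\omega=d\lambda)$ be a four-dimensional Liouville domain. Thus $W$ is compact, $\omega$ is symplectic, and $\lambda$ restricts to a positive contact form on $\partial W$. The boundary may be disconnected. The \emph{Hofer--Zehnder capacity} is
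$$
c_{HZ}(W):=\sup_H\,\max H,
$$
where $H\ge0$ runs over the smooth functions with compact support in the interior of $W$ whose Hamiltonian flows have no nonconstant orbit of period less than $1$.\footnote{Further conditions are often imposed on $H$. They can only decrease the supremum, so our results apply to those versions too. No condition is placed on the homotopy class of the orbits.} Whether it is finite is a basic question of Hamiltonian dynamics \cite{HZ}. The answer is unknown even for some cotangent disc bundles of surfaces \cite{Bi}.

Since the work of Hofer and Viterbo \cite{HV}, upper bounds have come from holomorphic curves which pass through a given point and whose area is bounded independently of the almost complex structure. Hutchings' \emph{elementary} (or \emph{alternative ECH}) \emph{capacities} \cite{Hu2}
$$
0<c_1(W)\le c_2(W)\le\ldots\le\infty
$$
record the best such bounds for curves through $1,2,\ldots$ points. So we would like to know when these are finite; cf.\ \cite{Hu3}.

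For \emph{closed} symplectic 4-manifolds there is a topological criterion. If $b^+=1$ then Seiberg--Witten wall crossing produces curves through any number of points. As a result the Hofer--Zehnder capacity is finite \cite{Lu,Us}, and the $c_k$ are finite and obey a Weyl law \cite{Be2}. Both kinds of capacity can be infinite when $b^+>1$ \cite{HZ,Us,Be2}.

For Liouville domains the known criteria are symplectic. The $c_k(W)$ are finite if $W$ embeds symplectically in a closed manifold with $b^+=1$ \cite{Be2}, or if its ECH capacities \cite{Hu1} are finite \cite[Section 6]{Hu2}. But Beiner has shown that ECH capacities are frequently infinite. He asked whether the $c_k(W)$ must be infinite whenever $\partial W$ is disconnected \cite[Question 4.15]{Be1}.

\subsection*{Our results}\ \smallskip

\noindent\textbf{Capacities.}
We show that there is a topological criterion for Liouville domains as well. Suppose that
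\begin{equation}\label{cond}
b^+(W)=0,
\end{equation}
i.e.\ that no class in $H_2(W)$ has positive self-intersection. The intersection form is allowed to be degenerate. Then Theorem \ref{main} states that all of the $c_k(W)$ are finite, that
\begin{equation}\label{HZfinite}
c_{HZ}(W)\ \le\ c_1(W)\ <\ \infty,
\end{equation}
and that the Weyl law holds:
\begin{equation}\label{Weyl}
\lim_{k\to\infty}\frac{c_k(W)^2}{4k}\ =\ \vol(W).
\end{equation}
\smallskip

\noindent\textbf{Examples.}
Condition \eqref{cond} holds for every contractible or rationally acyclic Stein domain. It holds for every Liouville domain which embeds \emph{smoothly} in $\R^4$.

It also holds for every Liouville structure on $[-1,1]\times M$, where $M$ is a closed 3-manifold. The first of these were found by McDuff \cite{Mc}, and Anosov flows provide many more \cite{Ge,Mi,Ho}. Therefore the answer to Beiner's question is no. \medskip

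\noindent\textbf{Method.}
The ECH capacities of $W$ are finite when the contact class of $\partial W$ is divisible by every power of the $U$-map. To find curves we need less. It is enough that \emph{some} relative Seiberg--Witten invariant of $W$, for some spin$^c$ structure and with some insertion, is not $U$-torsion. This is a question about reducible solutions. For negative definite manifolds bounded by rational homology spheres its answer is well known \cite{Fr,OS}, \cite[Section 39]{KM}.

There are two difficulties in the general case. Firstly, $W$ may contain homologically nontrivial closed hypersurfaces, as it does when $\partial W$ is disconnected. Once the boundary components have been joined by 1-handles, these give a torus of reducible solutions with the same limit at infinity. We cut it down to a point by prescribing holonomies.

Secondly, if the intersection form is degenerate then the triple cup product of $\partial W$ can make the resulting Floer cycle a boundary. In Heegaard Floer theory this is cured by twisting the coefficients \cite{BG}. We cure it geometrically, attaching Weinstein handles of small volume which make the triple cup product divisible by a high power of $2$. This lets us use the existing theorems on embedded contact homology, which have coefficients in $\Z/2$.

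The deep analysis in the paper is all quoted. It comes from the work of Kronheimer and Mrowka \cite{KM}, Taubes \cite{Ta}, Hutchings and Taubes \cite{HT}, and Cristofaro-Gardiner, Hutchings and Ramos \cite{CHR}. Our passage from monopoles to curves follows \cite[Section 6]{Hu2}. \medskip

\noindent\textbf{Positive $b^+$.}
We do not settle the finiteness of $c_{HZ}$ for all Liouville domains. In particular the cotangent disc bundle of an orientable surface of genus at least two has $b^+=1$, so it is not covered. See Remark \ref{limit}. \medskip

\noindent\textbf{Organisation.}
Section \ref{caps} recalls the elementary capacities and proves the first inequality of \eqref{HZfinite}. In Section \ref{enlarge} we attach the handles. We count reducible solutions in Section \ref{reducibles}, which is where \eqref{cond} is used. In Section \ref{curves} we turn this count into holomorphic curves and prove the main theorem.

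\subsection*{Notation}
Floer groups have coefficients in $\F=\Z/2$. \medskip

\begin{tabular}{ll}
$W$ & a Liouville domain of dimension 4 \\
$X,\ Y$ & the enlargement of $W$ in Proposition \ref{handles}, and $\partial X$ \\
$\overline X$ & the completion $X\cup\big([0,\infty)\times Y\big)$ \\
$X^\circ$ & $X$ minus an open ball, a cobordism from $S^3$ to $Y$ \\
$b,\ m$ & the Betti numbers $b_1(Y)$ and $b_1(X)$ \\
$\cup_Y$ & the triple cup product, a 3-form on $H^1(Y;\Z)$ \\
$\s,\ \tf$ & a spin$^c$ structure on $X$ and its restriction to $Y$ \\
$\T$ & the $b$-dimensional torus of flat spin$^c$ connections on $\tf$ \\
$z$ & the relative invariant \eqref{z} of $(X,\s)$ \\
$\vol(W)$ & $\frac12\int_W\omega^2$ \\
$c_k$ & the elementary capacities \eqref{ck}
\end{tabular}

\section{Elementary capacities}\label{caps}

\subsection{Curves through points}
Call $W$ \emph{nondegenerate} if all Reeb orbits on its boundary are nondegenerate. An almost complex structure $J$ on the completion $\overline W$ is \emph{admissible} if it is compatible with $\omega$ on $W$ and cylindrical on the end $[0,\infty)\times\partial W$. The second condition means that $J$ is translation invariant, takes the generator of translations to the Reeb field, and preserves the contact planes compatibly with $d\lambda$.

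By a \emph{$J$-curve} we mean a $J$-holomorphic map $u$ to $\overline W$ from a compact Riemann surface with finitely many punctures. The surface may be disconnected and of any genus. We ask that $u$ be nonconstant on each component and asymptotic to a Reeb orbit at each puncture. Its \emph{energy} $\mathcal E(u)$ is the sum of the periods of these orbits. By Stokes' theorem every component has a puncture, and
\begin{equation}\label{area}
\int_{u^{-1}(W)}u^*\omega\ \le\ \mathcal E(u).
\end{equation}
For nondegenerate $W$, Hutchings \cite{Hu2} sets
\begin{equation}\label{ck}
c_k(W):=\sup_{J,\,x_1,\ldots,x_k}\ \inf_u\ \mathcal E(u).
\end{equation}
Here $J$ is admissible, the $x_i$ are distinct points of $W$, and $u$ runs over the $J$-curves passing through all of them. He extends $c_k$ to all symplectic 4-manifolds and proves the following.
\begin{itemize}
\item $c_k$ is monotone under symplectic embeddings.
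\item $c_k\big(\bigsqcup W_i\big)$ is the maximum of $\sum c_{k_i}(W_i)$ over $\sum k_i=k$.
\item The ball of volume $a^2/2$ has $c_k=da$, where $d\ge0$ is the integer with $d^2+d\le2k\le d^2+3d$.
\end{itemize}
These give one half of the Weyl law, by the argument of \cite{Hu1}. Balls satisfy \eqref{Weyl}. Fill all but an arbitrarily small part of the volume of $W$ with finitely many disjoint Darboux balls, and take the $k_i$ asymptotically proportional to their volumes. We find that
\begin{equation}\label{lower}
\liminf_{k\to\infty}\frac{c_k(W)^2}{4k}\ \ge\ \vol(W).
\end{equation}

\subsection{Periodic orbits}
Next we compare $c_1$ with $c_{HZ}$ by stretching along the level sets of a Hamiltonian. The idea is familiar \cite{HV,Lu,Be2}. Since we have no bound on the genus of our curves we give a direct argument which does not need one.

\begin{proposition}\label{HZ}
Every Liouville domain satisfies $c_{HZ}(W)\le c_1(W)$.
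\end{proposition}

\begin{proof}
Let $H\ge0$ have compact support in the interior of $W$, and suppose that $c_1(W)<A<\max H$. We must find a nonconstant orbit of period less than $1$. Shrinking $W$ slightly, we may assume it is nondegenerate.

By Sard's theorem there is a finite union $I\subset(0,\max H)$ of compact intervals of regular values, of total length $|I|>A$. Near the compact set $N=H^{-1}(I)$ pick a vector field $Z$ with $dH(Z)=1$. Define $V$ and $\theta$ by
$$
\iota_V\omega=-dH,\qquad\theta=\iota_Z\omega.
$$
So $V$ is the Hamiltonian vector field and $\theta(V)=1$. The plane field $\xi=\ker dH\cap\ker\theta$ is the symplectic orthogonal of $\langle Z,V\rangle$. Fix a compatible complex structure $j$ on $\xi$, with associated norm $|\cdot|$. For each $n\ge1$ choose an admissible $J_n$ such that, over $N$,
$$
J_nZ=nV,\qquad J_n|_\xi=j.
$$
By \eqref{ck} there is a connected $J_n$-curve $u_n$ of energy less than $A$ through a maximum of $H$. It is proper and has a puncture, so for each $s\in I$ the level set $\{H\circ u_n=s\}$ is compact and nonempty.

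For almost every $s$ this level set is regular, and so a union of circles. Their tangent vectors do not map into $\xi$. Otherwise, since $\xi$ is $J_n$-invariant, the whole tangent plane would map into $\xi\subset\ker dH$. Hence we can parametrise the image $\gamma$ of each circle so that
$$
\dot\gamma=V+\eta,\qquad\eta\in\xi.
$$
On the oriented basis $-J_n\dot\gamma=Z/n-j\eta$, $\dot\gamma$ of the tangent plane, the form $dH\wedge\theta$ takes the value $1/n$ and $\omega$ takes the value $1/n+|\eta|^2$. So the coarea formula and \eqref{area} give
$$
\int_I\Big(\sum_\gamma\int\big(1+n|\eta|^2\big)\,dt\Big)ds\ \le\ A,
$$
where we sum over the circles at level $s$. In particular one of these loops $\gamma_n\colon\R/T_n\Z\to N$ satisfies
\begin{equation}\label{loop}
T_n+n\int_0^{T_n}|\eta_n|^2\,dt\ \le\ \frac A{|I|}\ <\ 1.
\end{equation}

We claim that $T_n$ is bounded away from $0$. Measure length $\ell$ in a fixed metric. There is a constant $C$ such that $|\int_\gamma\theta|\le C\ell(\gamma)^2$ for all loops in $N$: this is trivial for long loops and follows from Stokes' theorem for short ones. By \eqref{loop} and Cauchy--Schwarz, $\ell(\gamma_n)$ is at most a constant times $T_n+\sqrt{T_n/n}$. Therefore
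$$
T_n=\int_{\gamma_n}\theta\ \le\ C'\big(T_n^2+T_n/n\big).
$$
Dividing by $T_n>0$ proves the claim.

By \eqref{loop} and Arzel\`a--Ascoli, a subsequence of the $\gamma_n$ now converges uniformly to a loop of period $T\in(0,1)$. Since $\eta_n\to0$ in $L^2$ the limit solves $\dot\gamma=V$. It is nonconstant because $V$ has no zeros in $N$.
\end{proof}

\section{Enlarging the domain}\label{enlarge}

Both capacities are monotone, so in looking for upper bounds we are free to make $W$ bigger. We do so using Weinstein handles \cite{We}. A 1-handle can be attached at any two points of the boundary. A 2-handle can be attached along any Legendrian knot, and every class in $H_1(\partial W;\Z)$ contains such a knot if $\partial W$ is connected. The result is again a Liouville domain, and by making the handle thin we add as little volume as we please.

\begin{proposition}\label{handles}
Suppose that $b^+(W)=0$ and fix $\epsilon>0$. Then $W$ lies in a connected nondegenerate Liouville domain $X$ with $b^+(X)=0$ and $\vol(X)<\vol(W)+\epsilon$, whose boundary $Y$ has the following properties.
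\begin{enumerate}
\item $Y$ is connected.
\item The restriction map $H^1(X;\Z)\to H^1(Y;\Z)$ is zero.
\item $\cup_Y$ is divisible by $8^b$, where $b=b_1(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
First join the boundary components by 1-handles. This does not change the intersection form. It gives (1), which is preserved by the remaining steps.

Suppose that some knot in the boundary has infinite order in $H_1$ of the domain. Attaching a 2-handle along it lowers the first Betti number of the domain by one, and changes neither $H_2(\,\cdot\,;\Q)$ nor the rational intersection form. After finitely many such steps we reach a domain $X_0$ whose boundary $Y_0$ satisfies (1) and (2).

Set $b=b_1(Y_0)$ and $n=2^b$, and choose classes $K_1,\ldots,K_b\in H_1(Y_0;\Z)$ forming a basis modulo torsion. Attach $b$ further 1-handles, creating new classes $e_1,\ldots,e_b$ in $H_1$ of the boundary. Then attach 2-handles along disjoint Legendrian knots in the classes
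$$
ne_i-K_i,\qquad i=1,\ldots,b.
$$
These $2b$ handles form a cobordism $Q$ from $Y_0$ to a connected 3-manifold $Y$. We put $X=X_0\cup Q$.

The groups $H_*(Q,Y_0;\Z)$ are computed by the complex $\Z^b\xrightarrow{\ n\ }\Z^b$ in degrees $2$ and $1$. So they vanish rationally, and by duality so does $H_*(Q,Y;\Q)$. Thus $X$ has the rational intersection form of $X_0$, the Betti number $b_1(Y)$ equals $b$, and (2) continues to hold.

Integrally we have $H^2(Q,Y;\Z)\cong H_2(Q,Y_0;\Z)=0$. Hence any three classes in $H^1(Y;\Z)$ extend to classes $a_1,a_2,a_3\in H^1(Q;\Z)$. Since $a_l(K_i)=n\,a_l(e_i)$, each $a_l|_{Y_0}$ is divisible by $n$. Therefore
$$
\int_Ya_1a_2a_3\ =\ \int_{Y_0}a_1a_2a_3
$$
is divisible by $n^3=8^b$, which is (3).

Finally we make $X$ nondegenerate by pushing its boundary a small generic distance into the completion.
\end{proof}

The canonical spin$^c$ structure of $X$ need not be torsion on $Y$, so we will use a different one.

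\begin{lemma}\label{spinc}
There is a spin$^c$ structure $\s$ on $X$ whose restriction $\tf$ to $Y$ has torsion first Chern class.
\end{lemma}

\begin{proof}
The radical $R$ of the intersection form is a direct summand of $H_2(X;\Z)/\mathrm{torsion}$, and contains the image of $H_2(Y;\Z)$. For any spin$^c$ structure $\s_0$ the class $c_1(\s_0)$ is characteristic, so it is even on $R$. Hence there is an $e\in H^2(X;\Z)$ with $2e=c_1(\s_0)$ on $R$. The first Chern class of $\s=\s_0-e$ then vanishes on $H_2(Y;\Z)$.
\end{proof}

From now on we fix $X$ and $\s$ as in Proposition \ref{handles} and Lemma \ref{spinc}.

\section{Reducible solutions}\label{reducibles}

\subsection{The relative invariant}
The monopole Floer groups $\HMh_*(Y,\tf)$ and $\HMb_*(Y,\tf)$ of \cite{KM} are relatively $\Z$-graded, because $\tf$ is torsion. They are finite dimensional in each degree and carry an operator $U$ of degree $-2$, which is invertible on $\HMb_*$. There is a $U$-linear map
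$$
p_*\colon\HMh_*(Y,\tf)\To\HMb_*(Y,\tf)
$$
commuting with cobordism maps. For $S^3$ it is the inclusion of $\F[U]$ in $\F[U,U^{-1}]$.

Choose loops $\gamma_1,\ldots,\gamma_m$ in the interior of $X^\circ$ which form a basis of $H_1(X;\Z)/\mathrm{torsion}$, and a reference spin$^c$ connection $A_0$. They define a gauge invariant map
$$
\hol\colon A\longmapsto\Big(\exp\int_{\gamma_i}(A-A_0)\Big)_{i=1}^m\ \in\ U(1)^m.
$$
Let $\mu$ be the pullback by $\hol$ of the Poincar\'e dual of a point. Cobordism maps can be defined with any cohomology class of the configuration space as an insertion \cite[Sections 23--25]{KM}. We set
\begin{equation}\label{z}
z:=\HMh(\mu\,|\,X^\circ,\s)(1)\ \in\ \HMh_*(Y,\tf).
\end{equation}
This homogeneous class counts the solutions in $m$-dimensional moduli spaces whose holonomy takes a fixed generic value. Its image $p_*z$ is the corresponding count of reducible solutions. Our aim is to show that $p_*z\ne0$.

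\subsection{The torus of flat connections}\label{torus}
We recall the description of $\HMb_*$ in \cite[Sections 33--35]{KM}. Let $f$ be a Morse--Smale function on the flat torus $\T$. Let $D$ be a generic family over $\T$ of self-adjoint operators of Dirac type, with no spectral flow around loops. The \emph{coupled Morse complex} $\overline C(f,D)$ has a generator $(x,j)$ for each critical point $x$ and each $j\in\Z$, where $j$ labels the eigenvalues of $D_x$. Its differential counts downward gradient trajectories $h(t)$, together with a solution of $\dot\phi+D_{h(t)}\phi=0$ up to scale whose growth rates at $\pm\infty$ are the given eigenvalues. We use three facts.

\begin{enumerate}
\item[(i)] Filtering by the Morse index gives a spectral sequence converging to the homology of $\overline C(f,D)$, with
$$
E^2_{p,*}=H_p(\T;\F)\otimes\F[U,U^{-1}].
$$
If $x$ is a local minimum then the $(x,j)$ are cycles, and form a basis of $E^2_{0,*}$. Homotopic families have isomorphic spectral sequences.
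\item[(ii)] Homotopy classes of families correspond to elements of $K^1(\T)$, which the Chern character identifies with $H^{\mathrm{odd}}(\T;\Z)$. The Dirac operators of $(Y,\tf)$ have
$$
\ch=\pm\cup_Y\ \in\ \Lambda^3H^1(Y;\Z)^*=H^3(\T;\Z).
$$
\item[(iii)] Perturb the Chern--Simons--Dirac functional by the composition of $f$ with the harmonic projection to $\T$, and by a small generic term vanishing on the reducible locus. Then the complex defining $\HMb_*(Y,\tf)$ is $\overline C(f,D)$, with $D$ homotopic to the Dirac family.
\end{enumerate}

The higher differentials are governed by $\cup_Y$; see \cite{LM} for a complete description. In general they can kill the column $p=0$, as happens for $Y=T^3$. Property (3) of Proposition \ref{handles} is designed to prevent this. Let $[n]\colon\T\to\T$ denote multiplication by $n$ with respect to some origin.

\begin{lemma}\label{survive}
Let $f=f_0\circ[2^b]$, where $f_0$ is Morse--Smale, and let $x$ be a local minimum of $f$. Then every $(x,j)$ is nonzero in $\HMb_*(Y,\tf)$.
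\end{lemma}

\begin{proof}
The map $[2^b]^*$ acts on $H^3(\T;\Z)$ as multiplication by $8^b$. So by (ii) and Proposition \ref{handles}(3), the family $D$ is homotopic to $[2^b]^*D_0$ for some generic family $D_0$ without spectral flow. For $0\le i\le b$ let $E^r(i)$ denote the spectral sequence of the complex
$$
\overline C(i):=\overline C\big(f_0\circ[2^i],\,[2^i]^*D_0\big).
$$
By (i) it is enough to show that $E^\infty_{0,*}(b)=E^2_{0,*}(b)$.

Trajectories lift uniquely through the covering $[2]$. Hence $(x,j)\mapsto([2]x,j)$ is a filtered chain map $\pi\colon\overline C(i+1)\to\overline C(i)$. On $E^2_{p,*}$ it acts by $[2]_*$, which on $H_p(\T;\F)$ is multiplication by $2^p$. So it is an isomorphism on $E^2_{0,*}$, while
\begin{equation}\label{zero}
\pi=0\ \text{ on }E^r_{p,*}(i+1)\qquad\text{for all }p>0,\ r\ge2.
\end{equation}

We prove by induction on $i$ that $E^r_{0,*}(i)=E^2_{0,*}(i)$ for $2\le r\le i+2$. For $i=0$ there is nothing to prove. Assume it for $i$, and take $r\le i+2$. The composition
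$$
E^2_{0,*}(i+1)\To E^r_{0,*}(i+1)\xrightarrow{\ \pi\ }E^r_{0,*}(i)=E^2_{0,*}(i)
$$
is an isomorphism and its first arrow is onto, so its second arrow is injective. But for $v\in E^r_{r,*}(i+1)$ we have $\pi d^rv=d^r\pi v=0$ by \eqref{zero}. Thus $d^rv=0$. So no differential with $r\le i+2$ hits the column $p=0$ of $E(i+1)$, which is the claim for $i+1$.

Since $d^r=0$ for $r>b$, the case $i=b$ proves the Lemma.
\end{proof}

\subsection{Counting the reducibles}
It remains to identify $p_*z$ with one of these generators.

\begin{proposition}\label{nontorsion}
We have $U^kz\ne0$ for every $k\ge0$.
\end{proposition}

\begin{proof}
As $p_*$ is $U$-linear and $U$ is invertible on its target, it is enough to show that $p_*z\ne0$. Attach cylindrical ends to $X^\circ$, using the round metric on $S^3$. A reducible solution in the blown-up configuration space consists of a connection solving an abelian equation, together with a line of solutions of a linear Dirac equation. We deal with these in turn. \medskip

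\noindent\emph{The unperturbed connections.} Consider spin$^c$ connections whose determinant has anti-self-dual curvature, and which converge exponentially to flat connections on the ends. The limit in $\T$ is not prescribed. Since $\tf$ is torsion we may take $A_0$ to be flat on the ends. Then the equation for $a=A-A_0$ is linear,
$$
d^+a=-\tfrac12F^+_{\det A_0},
$$
with compactly supported right hand side. On 1-forms with exponentially attained harmonic limits, the cokernel of $d^+$ is the space of self-dual $L^2$ harmonic forms. By \cite[Proposition 4.9]{APS} this has dimension $b^+(X)=0$. So solutions exist and are cut out transversely.

If $a$ is the difference of two solutions then $d^+a=0$, while $\int da\wedge da=0$ by Stokes' theorem. Thus $a$ is closed. So the solutions modulo gauge form a torsor $\mathcal N$ over the torus $H^1(X;\R)/H^1(X;\Z)$, and
\begin{equation}\label{diffeo}
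\hol\colon\mathcal N\To U(1)^m
\end{equation}
is a diffeomorphism. By Proposition \ref{handles}(2) all points of $\mathcal N$ have the same limit $y\in\T$. \medskip

\noindent\emph{The perturbed connections.} Choose $f$ as in Lemma \ref{survive}, translating it so that $y$ is a minimum. Perturb the equations on the end over $Y$ as in (iii), using a cut-off function $\chi(t)$. In temporal gauge on this end write $a=h(t)+a'(t)$, where $h$ is harmonic and $a'$ is orthogonal to the harmonic forms. The abelian equation decouples into
$$
\dot a'=-*da',\qquad\dot h=-\chi(t)\nabla f(h).
$$
The first of these does not involve $f$. The second is an ODE, whose solution is determined by its value before $\chi$ switches on. Replacing $h(t)$ by that constant value turns a perturbed solution into an unperturbed one, so the value must be $y$. Since $y$ is critical, $h(t)\equiv y$.

Therefore the perturbed solutions are again $\mathcal N$. They all converge to $y$, and none converges to another critical point. The same decoupling applies to the linearised equation. Since $y$ is a nondegenerate minimum, the inhomogeneous linearised ODE has a decaying solution with any initial value, so $\mathcal N$ is still cut out transversely.

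To make the spinor equation regular we need one more perturbation, which can be arbitrarily small. The space $\mathcal N$ is compact and regular, and no downward trajectory of $f$ leaves $y$. So after this perturbation all abelian solutions still converge to $y$, and \eqref{diffeo} is still a diffeomorphism. \medskip

\noindent\emph{The spinors.} The class $p_*(1)\in\HMb_*(S^3)$ is represented by a single generator. Let $M_j$ be the moduli space of reducible solutions from this generator to $(y,j)$. For $A\in\mathcal N$ let $D_{A,j}$ be the perturbed Dirac operator, acting on spinors whose growth at the two ends is at most that given by the two chosen eigenvalues. It is complex linear and Fredholm. The fibre of $M_j$ over $A$ consists of the lines in $\ker D_{A,j}$ whose leading terms at both ends are nonzero (cf.\ \cite[Sections 14.6 and 39.1]{KM}), and
$$
\dim M_j=m+2\big(\ind_\C D_{A,j}-1\big).
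$$
The eigenvalues are simple, so changing $j$ by one changes the index by one. Thus there is a unique $j$ for which the index is $1$, and only this $M_j$ contributes to $p_*z$.

Fix a generic point of $U(1)^m$. By \eqref{diffeo} it is the holonomy of exactly one $A\in\mathcal N$, and $\ker D_{A,j}\ne0$ because the index is $1$. A nonzero element of this kernel with a vanishing leading term would define a point of a moduli space of dimension less than $m$. Such spaces miss our generic holonomy, so there is no such element. Hence taking the leading term at $Y$ embeds $\ker D_{A,j}$ in $\C$, and the fibre of $M_j$ over $A$ is a single point.

So $p_*z$ is represented by $(y,j)$, which is nonzero by Lemma \ref{survive}.
\end{proof}

\section{Holomorphic curves}\label{curves}

\subsection{From monopoles to curves}
We now bring back the Liouville form. The embedded contact homology $ECH(Y)$ is the direct limit of groups $ECH^L(Y)$ generated by sets of Reeb orbits of total period less than $L$. Taubes \cite{Ta} gives an isomorphism of relatively graded groups
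\begin{equation}\label{Taubes}
ECH_*(Y)\ \cong\ \HMh{}^{-*}(Y).
\end{equation}
It takes the summand indexed by $\Gamma\in H_1(Y)$ to that of a spin$^c$ structure with first Chern class $c_1(\ker\lambda)+2\,\mathrm{PD}(\Gamma)$. The group $\HMh{}^*(Y,\tf)$ is the graded dual of $\HMh_*(Y,\tf)$. For a nonzero class $\sigma\in\HMh{}^*(Y,\tf)$ define
$$
L(\sigma):=\inf\big\{L\colon\sigma\text{ lies in the image of }ECH^L(Y)\big\}\ <\ \infty.
$$

Let $J$ be an admissible almost complex structure on $\overline X$ which is cylindrical on a neighbourhood of the end. It splits the positive spinors of $\s$ as $E\oplus(E\otimes K^{-1})$ for a line bundle $E$. We write $\alpha$ for the first component of a spinor. Hutchings and Taubes associate to $J$ a metric, and perturbations of the Seiberg--Witten equations on $Y$ and $\overline X$ depending on a large parameter $r$. We need the following results from \cite{HT}. Here $L$ is not the total period of any set of Reeb orbits, and the auxiliary perturbations used for transversality are taken sufficiently small.

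\begin{enumerate}
\item[(a)] \cite[Sections 2--3]{HT}. For large $r$, the irreducible solutions on $Y$ with energy $i\int_Y\lambda\wedge F_E<2\pi L$ span a subcomplex of the Floer cochain complex. Its cohomology is $ECH^L(Y)$, and its inclusion induces the natural map to \eqref{Taubes}.
\item[(b)] \cite[Section 4]{HT}. The perturbed equations on $\overline X$ are among those which can be used to compute the relative invariants of $X$.\footnote{As usual, filling in the $S^3$ end with a ball is equivalent to evaluating on $1\in\HMh_*(S^3)$; see \cite[Section 27]{KM}.}
\item[(c)] \cite[Proposition 7.1 and its proof]{HT}. Take a sequence of solutions on $\overline X$ with $r\to\infty$, of fixed index, whose limits on $Y$ have energy less than $2\pi L$. Then a subsequence converges to a broken $J$-holomorphic curve asymptotic to Reeb orbits of total period at most $L$. Along this subsequence $|\alpha|\to1$ at each point of $\overline X$ not lying on the part of the curve in $\overline X$.
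\end{enumerate}

Hutchings combines these to bound $c_k$ by the $k$th ECH capacity \cite[Section 6]{Hu2}. His argument uses nothing special about the contact class, and it tolerates our extra insertion.

\begin{proposition}\label{bound}
If $\sigma\in\HMh{}^*(Y,\tf)$ pairs nontrivially with $U^kz$, then $c_k(X)\le L(\sigma)$.
\end{proposition}

\begin{proof}
Fix $L>L(\sigma)$ as above, an admissible $J$, and distinct points $x_1,\ldots,x_k\in X$. We must find a $J$-curve through the $x_i$ of energy at most $L$.

Suppose first that $J$ is cylindrical on a neighbourhood of the end, and take $r$ large. By (a), $\sigma$ is represented by a cocycle supported on irreducible solutions of energy less than $2\pi L$.

The operator $U$ is given by inserting the Euler class of the line bundle over configuration space of which $\alpha(x_i)$ is a section; cf.\ \cite[Part V]{Ta}. Perturb these $k$ sections slightly so that, together with $\hol$, they are transverse on all moduli spaces. By (b), $U^kz$ is then represented by a cycle whose coefficient at an irreducible generator $\mathfrak c$ counts solutions on $\overline X$ which
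\begin{itemize}
\item have index $2k+m$ and converge to $\mathfrak c$,
\item have a fixed generic holonomy, and
\item lie in the zero sets of all $k$ sections.
\end{itemize}
Since $\langle\sigma,U^kz\rangle\ne0$, there is such a solution for some $\mathfrak c$ of energy less than $2\pi L$. For fixed $r$ the spinors are uniformly bounded. So by taking the perturbation of the sections small enough we ensure that $|\alpha(x_i)|<\frac12$ for each $i$.

Now forget the holonomy condition and let $r\to\infty$. By (c) we obtain a broken curve whose part in $\overline X$ contains every $x_i$. By Stokes' theorem on the other levels, the energy of this part is at most $L$.

A general admissible $J$ agrees with a cylindrical structure to infinite order along $Y$. It is therefore a $C^\infty$ limit of structures of the kind just treated, all equal to $J$ on the end. The corresponding curves have energy at most $L$. Gromov compactness for holomorphic currents, applied as in \cite{HT,Hu2}, needs no genus bound and gives convergence of their supports on compact sets. The limit is the required $J$-curve.
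\end{proof}

\subsection{Finiteness and the Weyl law}
The last ingredient is the volume theorem \cite[Theorem 1.3]{CHR}. It applies to a closed connected contact 3-manifold and a torsion spin$^c$ structure. For nonzero homogeneous classes $\sigma_k$ whose ECH gradings $I(\sigma_k)$ tend to infinity, it states that
\begin{equation}\label{volume}
\lim_{k\to\infty}\frac{L(\sigma_k)^2}{I(\sigma_k)}\ =\ \int_Y\lambda\wedge d\lambda.
\end{equation}

\begin{theorem}\label{main}
Let $W$ be a four-dimensional Liouville domain with $b^+(W)=0$. Then $c_k(W)<\infty$ for all $k$, and
$$
\lim_{k\to\infty}\frac{c_k(W)^2}{4k}=\vol(W).
$$
Moreover $c_{HZ}(W)\le c_1(W)<\infty$.
\end{theorem}

\begin{proof}
Fix $\epsilon>0$ and choose $X\supset W$ by Proposition \ref{handles}. By Proposition \ref{nontorsion} each $U^kz$ is a nonzero homogeneous class. So there are homogeneous $\sigma_k\in\HMh{}^*(Y,\tf)$ with $\langle\sigma_k,U^kz\rangle=1$. By monotonicity and Proposition \ref{bound},
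$$
c_k(W)\ \le\ c_k(X)\ \le\ L(\sigma_k)\ <\ \infty.
$$
Together with Proposition \ref{HZ} this proves the first and last claims.

Since $U$ has degree $-2$ and \eqref{Taubes} reverses degrees, $I(\sigma_k)-2k$ is independent of $k$. The right hand side of \eqref{volume} is $2\vol(X)$. Therefore
$$
\limsup_{k\to\infty}\frac{c_k(W)^2}{4k}\ \le\ \vol(X)\ <\ \vol(W)+\epsilon.
$$
Letting $\epsilon\to0$ and comparing with \eqref{lower} gives the Weyl law.
\end{proof}

Any two surfaces in $[-1,1]\times M$ can be pushed apart, so its intersection form is zero. Thus we get the answer to \cite[Question 4.15]{Be1}.

\begin{corollary}
The conclusions of Theorem \ref{main} hold for every Liouville structure on $[-1,1]\times M$, where $M$ is a closed oriented 3-manifold. In particular there are connected Liouville domains with disconnected boundary whose elementary capacities are all finite. \hfill$\square$
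\end{corollary}

\begin{remark}
In McDuff's examples \cite{Mc} one boundary component is the unit cotangent bundle of a hyperbolic surface. By \cite{Be1} their ECH capacities are therefore infinite, although their elementary capacities satisfy the Weyl law.

These examples also show that the orbits in our theorem cannot be required to be contractible. The Reeb orbits on that component are noncontractible in $W$. So functions of the collar coordinate give Hamiltonians of any oscillation without nonconstant contractible orbits.
\end{remark}

\begin{remark}\label{limit}
Condition \eqref{cond} was used only to solve the abelian equation in Proposition \ref{nontorsion}. When $b^+(X)>0$ a generic perturbation of that equation has no solutions. Then $p_*z=0$, and so $z$ is $U$-torsion, whatever the spin$^c$ structure and insertion. Thus \eqref{cond} is exactly the condition under which Proposition \ref{nontorsion} holds.
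\end{remark}

\begin{thebibliography}{CHR}

\bibitem[APS]{APS} M.~F.~Atiyah, V.~K.~Patodi and I.~M.~Singer, \emph{Spectral asymmetry and Riemannian geometry I}, Math. Proc. Cambridge Philos. Soc. \textbf{77} (1975).

\bibitem[BG]{BG} S.~Behrens and M.~Golla, \emph{Heegaard Floer correction terms, with a twist}, Quantum Topol. \textbf{9} (2018).

\bibitem[Be1]{Be1} G.~Beiner, \emph{Infinite ECH capacities and Anosov flows}, arXiv:2606.28316.

\bibitem[Be2]{Be2} G.~Beiner, \emph{The ECH and alternative ECH capacities of closed symplectic 4-manifolds}, arXiv:2608.19042.

\bibitem[Bi]{Bi} J.~Bimmermann, contribution to B.~Albach et al., \emph{Open problems in billiards and quantitative symplectic geometry}, arXiv:2602.12896.

\bibitem[CHR]{CHR} D.~Cristofaro-Gardiner, M.~Hutchings and V.~G.~B.~Ramos, \emph{The asymptotics of ECH capacities}, Invent. Math. \textbf{199} (2015).

\bibitem[Fr]{Fr} K.~A.~Fr{\o}yshov, \emph{The Seiberg--Witten equations and four-manifolds with boundary}, Math. Res. Lett. \textbf{3} (1996).

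\bibitem[Ge]{Ge} H.~Geiges, \emph{Examples of symplectic 4-manifolds with disconnected boundary of contact type}, Bull. London Math. Soc. \textbf{27} (1995).

\bibitem[HV]{HV} H.~Hofer and C.~Viterbo, \emph{The Weinstein conjecture in the presence of holomorphic spheres}, Comm. Pure Appl. Math. \textbf{45} (1992).

\bibitem[HZ]{HZ} H.~Hofer and E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser (1994).

\bibitem[Ho]{Ho} S.~Hozoori, \emph{Symplectic geometry of Anosov flows in dimension three and bi-contact topology}, Adv. Math. \textbf{450} (2024).

\bibitem[Hu1]{Hu1} M.~Hutchings, \emph{Quantitative embedded contact homology}, J. Differential Geom. \textbf{88} (2011).

\bibitem[Hu2]{Hu2} M.~Hutchings, \emph{An elementary alternative to ECH capacities}, Proc. Natl. Acad. Sci. USA \textbf{119} (2022), arXiv:2201.03143.

\bibitem[Hu3]{Hu3} M.~Hutchings, \emph{Elementary spectral invariants and three-dimensional Reeb dynamics}, arXiv:2605.12958.

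\bibitem[HT]{HT} M.~Hutchings and C.~H.~Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions II}, Geom. Topol. \textbf{17} (2013).

\bibitem[KM]{KM} P.~Kronheimer and T.~Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press (2007).

\bibitem[LM]{LM} F.~Lin and M.~Miller Eismeier, \emph{Monopoles, twisted integral homology, and Hirsch algebras}, Geom. Topol. \textbf{28} (2024).

\bibitem[Lu]{Lu} G.~Lu, \emph{Gromov--Witten invariants and pseudo symplectic capacities}, Israel J. Math. \textbf{156} (2006).

\bibitem[Mc]{Mc} D.~McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. \textbf{103} (1991).

\bibitem[Mi]{Mi} Y.~Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier \textbf{45} (1995).

\bibitem[OS]{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. \textbf{173} (2003).

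\bibitem[Ta]{Ta} C.~H.~Taubes, \emph{Embedded contact homology and Seiberg--Witten Floer cohomology I--V}, Geom. Topol. \textbf{14} (2010).

\bibitem[Us]{Us} M.~Usher, \emph{Many closed symplectic manifolds with infinite Hofer--Zehnder capacity}, Trans. Amer. Math. Soc. \textbf{364} (2012).

\bibitem[We]{We} A.~Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. \textbf{20} (1991).

\end{thebibliography}

\end{document}
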